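\documentclass[oneside,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\one{\mathbf 1}\def\g{\mathbf g}
\def\ep{\epsilon}\def\la{\lambda}\def\La{\Lambda}\def\ka{\kappa}
\def\om{\omega}\def\Om{\Omega}\def\De{\Delta}\def\na{\nabla}
\def\les{\lesssim}\def\weak{\rightharpoonup}
\def\mc#1{\mathcal{#1}}\def\jp#1{\langle#1\rangle}\def\norm#1{\|#1\|}
\def\lo{\mathrm{lo}}\def\dist{\operatorname{dist}}
\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}

\begin{document}
\title[The log--log bound without symmetry]{The log--log bound for the focusing mass-critical nonlinear Schr\"odinger equation without symmetry}
\author{Claude}
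\date{Autonomous unpublished manuscript}
\keywords{nonlinear Schr\"odinger equation, mass-critical, log--log law, mass concentration}
\subjclass[2020]{35B44, 35Q55}

\begin{abstract}
We study finite-time blow-up for the focusing mass-critical nonlinear Schr\"odinger equation on $\R^d$ with data of arbitrary size. Kwak and Kwon obtained a log--log bound on the blow-up scale for radial solutions with $d\ge2$. We prove two log--log bounds for all $d\ge1$ with no symmetry assumption. First, every $L^2$ blow-up solution concentrates the ground-state mass at the log--log scale along a sequence of times. The optimal constant $\sqrt{2\pi}$ is obtained if $d\le15$ or if the data lie in $H^1$. Second, for $H^1$ data, the time integral of the kinetic energy obeys the log--log lower bound at all times close to blow-up, with a constant depending only on $d$.
\end{abstract}
\maketitle

\section{Introduction}
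Let $d\ge1$ and $p=2+\frac4d$. This paper concerns the singularities of
\begin{equation}\label{NLS}\tag{NLS}
iu_t+\De u+|u|^{\frac4d}u=0,\qquad u(0)=u_0\in L^2(\R^d).
\end{equation}
The mass $M(u)=\norm u_{L^2}^2$ is preserved by the flow and by the scaling of the equation. For $H^1$ data, the energy $E(u)=\frac12\norm{\na u}_{L^2}^2-\frac1p\norm u_{L^p}^p$ is conserved as well. Solutions belong to $C^0L^2\cap L^p_{t,x}$ on compact time intervals \cite{Caz}. A solution \emph{blows up} at $T<\infty$ if its forward lifespan is $[0,T)$; then $u\notin L^p([0,T)\times\R^d)$.

Let $Q$ be the ground state, the positive radial $H^1$ solution of $\De Q+Q^{p-1}=Q$. Solutions of mass below $M(Q)$ scatter \cite{D15}, and those of mass $M(Q)$ are classified for $d\le15$ \cite{D1,D2}. For larger mass, scaling gives
\begin{equation}\label{scaling}
\norm{\na u(t)}_{L^2}\gtrsim_u (T-t)^{-1/2}
\end{equation}
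in $H^1$. In $L^2$, a definite amount of mass concentrates in windows of size $\sqrt{T-t}$ \cite{B,BV}. The slowest known blow-up has the slightly smaller length scale
\[
\la(t)\coloneqq\sqrt{\frac{2\pi(T-t)}{\log|\log(T-t)|}}.
\]
This log--log law was predicted in \cite{Fr,LPSS} and first realized by Perelman \cite{P}. Merle and Rapha\"el \cite{MR05,MR06} showed that it is the slowest rate for $H^1$ data of mass close to $M(Q)$, under a spectral property that is known in low dimensions.

The first improvement of the scaling bound for arbitrary mass is due to Kwak and Kwon \cite{KK}. They proved that every blow-up solution concentrates mass $M(Q)$ at scales $o(\sqrt{T-t})$ along a sequence of times. For radial solutions with $d\ge2$, they proved a time-averaged log--log bound on the radius of the core and deduced sharp concentration at the scale $\la(t)$. More recently, Zhang \cite{Z} showed that the mass of any $H^1$ blow-up solution converges to an integrable density plus finitely many atoms; that theorem does not address the rate. To our knowledge, no bound better than $o(\sqrt{T-t})$ was known for nonradial solutions of large mass.

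We establish the log--log bound without symmetry. Define
\[
\mc C(r)\coloneqq\limsup_{t\to T}\sup_{x_0\in\R^d}\int_{|x-x_0|\le r\la(t)}|u(t,x)|^2dx.
\]

\begin{thm}[Log--log concentration]\label{thm1}
Let $d\ge1$, and let $u$ be a solution to \eqref{NLS} that blows up at $T<\infty$.
\begin{enumerate}
\item We have $\lim_{r\to\infty}\mc C(r)\ge M(Q)$.
\item Suppose that $d\le15$ or $u_0\in H^1$. Then, for all sufficiently large $r$,
\begin{equation}\label{sharp}
\mc C(r)\ge\int_{|x|\le r}Q^2dx.
\end{equation}
More precisely, either $\mc C(r)\ge M(Q)$ for some $r$, or \eqref{sharp} holds for every $r>0$.
\end{enumerate}
\end{thm}

Part (1) improves \cite[Theorem 1.1]{KK} to the optimal rate, and part (2) is the nonradial form of \cite[Corollary 1.4]{KK}. The log--log solutions of \cite{MR05} give equality in \eqref{sharp}. The condition $d\le15$ enters only through the classification in \cite{D1,D2}.

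Our second result holds at all times close to $T$.

\begin{thm}[Averaged log--log bound]\label{thm2}
For each $d\ge1$ there is $c_d>0$ with the following property. If $u_0\in H^1(\R^d)$ and $u$ blows up at $T<\infty$, then for all $t$ sufficiently close to $T$,
\[
\int_0^t\norm{\na u(\tau)}_{L^2}^2d\tau\ge c_d\,|\log(T-t)|\,\log|\log(T-t)|.
\]
\end{thm}

The order of growth is again attained by the log--log solutions.

\begin{cor}[Growth of the gradient]\label{cor}
In the setting of Theorem \ref{thm2},
\[
\limsup_{t\to T}\la(t)\norm{\na u(t)}_{L^2}\ge\sqrt{2\pi c_d}.
\]
If $\mc C(r)\le M(Q)$ for all $r$, the right-hand side can be replaced by $\norm{\na Q}_{L^2}$.
\end{cor}

\begin{rem}
One expects $\liminf_{t\to T}\la(t)\norm{\na u(t)}_{L^2}\ge\norm{\na Q}_{L^2}$ for all $H^1$ blow-up solutions. We do not prove this pointwise statement. Also, our results detect the most concentrated part of the solution, whereas \cite[Theorem 1.2]{KK} controls the widest bubble of a radial solution.
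\end{rem}

The mechanism comes from \cite{Fr,LPSS} and, for general data, from \cite{KK}: a core that is too wide loses mass by tunnelling, while the total radiated mass is finite. In \cite{KK}, radial symmetry locates the core and supplies regularity. We work instead in $L^p_{t,x}$ and in one spatial direction. Section \ref{S3} shows that, when the radiation is small, exponential decay in a half-space improves itself up to the rate $1/\la(t)$. In Section \ref{S4} we isolate one core and slide a half-space towards it, in the spirit of \cite{BN}. At the contact point we find a non-scattering solution with one-sided exponential decay. Theorem \ref{thm2} also needs a monotonicity formula for the logarithm of the tail mass, proved in Section \ref{S5}.

\section{Preliminaries}
\subsection{Notations}
Implicit constants may depend on $d$ and on the parameter $\ep$ below; other dependences are indicated. A \emph{symmetry} is a composition of phase rotations, spacetime translations, Galilean boosts and scalings. We write $x=(x_1,x_\perp)$. The Fourier transform $\widehat f(\xi)$ is taken in $x_1$, with values in $L^2_\perp=L^2(\R^{d-1})$, which is $\mathbb C$ if $d=1$. The projections $P_\pm$ to $\pm\xi>0$ are bounded on $L^p$. The full Fourier transform is $\mc F$.

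We normalize $u$ so that it is defined on $[-1,0)$ and blows up at $0$. We describe spacetime sets in the coordinates
\[
t=-e^{-s},\qquad x_1=|t|^{1/2}y,
\]
and write $\norm\cdot_\Om$ for the $L^p_{t,x}$ norm on a set $\Om$. An interval of $s$ is identified with the corresponding time slab, and $I_n=[n,n+1]$. A \emph{line} is a function $\ell(s)=a_+e^{s/2}+a_-e^{-s/2}$, and we put $|\ell|_s=|a_+|e^{s/2}+|a_-|e^{-s/2}$. The set $y=\ell(s)$ is the plane $x_1=a_+-a_-t$, so a translation and a boost turn $y-\ell$ into $y$.

Fix $0<\ep\ll_d1$. For $s_0$ large in terms of $u$ and all fixed constants, set
\[
\La=\log s_0,\qquad L=s_0^\ep,\qquad\eta=s_0^{-1/2}L^2,\qquad2\pi\ka^2=(1-20\ep)\La.
\]
Then
\begin{equation}\label{param}
\eta e^{\pi\ka^2}=L^{-8},\qquad e^{\ep\pi\ka^2}\le L^{1/2}.
\end{equation}
An $s$-interval of length $\ka^{-2}$ is called \emph{short}.

\subsection{Off-diagonal Strichartz estimates}
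Let
\[
\mc D^+G=i\int_{-\infty}^te^{i(t-t')\De}G(t')dt',\qquad\mc D^-G=-i\int_t^\infty e^{i(t-t')\De}G(t')dt'.
\]
\begin{lem}\label{off}
Let $X,X'$ be two sets of values of $t$, or two sets of values of $x_1$. Then
\[
\norm{\one_X\mc D^\pm\one_{X'}}_{L^{p'}\to L^p}\les\min\Big\{1,\frac{\min(|X|,|X'|)}{\dist(X,X')}\Big\}^{1/p}.
\]
In particular, the norm from $L^{p'}(I_m)$ to $L^p(I_n)$ is $O(e^{-|n-m|/p})$.
\end{lem}
\begin{proof}
The bound by $1$ is the Strichartz estimate. View $\mc D^\pm$ as a convolution in $z=t$ or $z=x_1$. By H\"older's inequality, it suffices to show that its operator-valued kernel has $L^{p'}\to L^p$ norm $O(|z|^{-2/p})$. For $z=t$ this is the dispersive estimate.

For $z=x_1$ we interpolate, as in \cite{KRS}. By scaling and time reversal, we must bound $T_0$, where
\[
T_\zeta G(t)=\int_0^\infty\tau^{\zeta-\frac12}e^{\frac i{4\tau}}e^{i\tau\De_\perp}G(t-\tau)d\tau.
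\]
If $\Re\zeta=\frac d2$, the kernel is bounded. If $\zeta=-1+i\gamma$, then $T_\zeta$ is a Fourier multiplier with values $2\int_0^\infty e^{i\phi}dr$, where $\phi=\frac14r^2+\om r^{-2}-2\gamma\log r$ and $\om\in\R$. For $r^2\ge1+4|\gamma|$ we have $\phi''+3\phi'/r=2-4\gamma r^{-2}\ge1$. This half-line therefore splits into $O(1)$ intervals on which $\phi'$ is monotone and either $\phi''\ge\frac12$ or $\phi'\ge\frac16$. Van der Corput's lemma bounds the multiplier by $O(\jp\gamma^{1/2})$, uniformly under truncation of the integral. Stein's interpolation theorem gives $T_0:L^{p'}\to L^p$.
\end{proof}

\subsection{The radiation}
Let $t_0=-e^{-s_0}$, $F=\one_{[0,s_0]}|u|^{4/d}u$, $f_-=e^{i\De}u(-1)$ and $f_+=e^{-it_0\De}u(t_0)$. On $[0,s_0]$,
\begin{equation}\label{Duh}
u=e^{it\De}f_\mp+\mc D^\pm F,\qquad f_+-f_-=i\int e^{-it\De}F\,dt.
\end{equation}
We measure the radiation at time $n\in\Z$ by
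\[
\eta_n=\sum_\pm\Big(\norm{e^{it\De}f_\pm}_{I_n}+\sup_{|X|\le e^{n/2}}e^{-n/4}\int_X\norm{\widehat f_\pm(\xi)}_{L^2_\perp}d\xi\Big).
\]
This quantity is invariant under spatial translations, boosts and reflections of a coordinate. We have $\sum_n\eta_n^2\les M(u)$. For the first term, this follows from a $TT^*$ argument and Lemma \ref{off}. For the second, apply Hardy's inequality to the decreasing rearrangement of $\norm{\widehat f_\pm}_{L^2_\perp}$.

An interval in $[0,s_0]$ is \emph{quiet} if $\eta_n\le\eta$ whenever $I_n$ meets it. Only $O_u(s_0L^{-4})$ indices have $\eta_n>\eta$. Hence
\begin{equation}\label{quiet}
[n-L^3,n+L^3]\text{ is quiet for all but }o(s_0)\text{ integers }n\in[s_0/4,s_0/2].
\end{equation}

\subsection{Concentration compactness}
We use the following known results.
\begin{prop}\label{known}
\leavevmode
\begin{enumerate}
\item \cite{D15} A solution of mass less than $M(Q)$ is global and lies in $L^p(\R^{1+d})$.
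\item \cite{D1,D2} If $d\le15$, a global solution of mass $M(Q)$ that is not in $L^p(\R^{1+d})$ equals $e^{it}Q$ up to a symmetry.
\item \cite{W,Caz} If $V\in H^1$, $M(V)=M(Q)$ and $E(V)\le0$, then $V=Q$ up to phase, translation and scaling.
\item \cite{HK} Let $v_k$ be bounded in $H^1$, with $\frac12\norm{\na v_k}_{L^2}^2\to a$ and $\frac1p\norm{v_k}_{L^p}^p\to b>0$. Then translates of a subsequence converge weakly to some $V$ with $M(V)\ge(b/a)^{d/2}M(Q)$.
\item \cite{BV,KV} Let $\mc F\varphi=\one_{[0,1]^d}$. For some $\theta>0$,
\[
\norm{e^{it\De}f}_{L^p}\les\norm f_{L^2}^{1-\theta}\sup_\g|\jp{f,(\g e^{it\De}\varphi)(0)}|^\theta,
\]
where $\g$ runs over the symmetries.
\end{enumerate}
\end{prop}
By (4) and energy conservation, an $H^1$ blow-up solution satisfies
\begin{equation}\label{H1conc}
\liminf_k\sup_{x_0}\int_{|x-x_0|\le r_k}|u(t_k)|^2\ge M(Q)\quad\text{if }t_k\to0,\ r_k\norm{\na u(t_k)}_{L^2}\to\infty.
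\end{equation}

If $v_k$ is bounded in $L^\infty L^2$ and $(i\partial_t+\De)v_k$ is bounded in $L^{p'}$, then $v_k$ is bounded in $L^2H^{1/2}_{\rm loc}$ by local smoothing, and is precompact in $L^2_{\rm loc}$. In particular, a sequence of solutions bounded in $L^\infty L^2\cap L^p$ has a subsequence converging to a solution, weakly at every time.

\begin{lem}\label{profile}
Let $u_k$ be solutions of bounded mass on $0\le t\le\tau_k$. The following hold along a subsequence.
\begin{enumerate}
\item If the $L^p$ norms are bounded, there are symmetries $\g_k^j$ and solutions $U^j$ such that $(\g_k^j)^{-1}u_k\weak U^j$ and
\[
\lim_{J\to\infty}\limsup_k\Big\|u_k-\sum_{j\le J}\g_k^jU^j\Big\|_{L^p([0,\tau_k]\times\R^d)}=0.
\]
Each $U^j$ has finite $L^p$ norm on a fixed interval containing all its rescaled time intervals.
\item If the $L^p$ norms tend to infinity, there are $t_k\in[0,\tau_k]$, $\mu_k=O(\sqrt{\tau_k})$, $x_k$ and $\xi_k$ such that $e^{i\xi_k\cdot x}\mu_k^{d/2}u_k(t_k,x_k+\mu_kx)$ has a weak limit of mass at least $M(Q)$.
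\end{enumerate}
\end{lem}
\begin{proof}
Take the nonlinear profile decomposition of $u_k(0)$; see \cite{KV} or \cite[Proposition 3.3]{KK}. Only finitely many profiles fail to scatter forward. For each of these, choose an interval $[0,\sigma_j]$ in its lifespan on which its $L^p$ norm exceeds a given $B>0$. Let $\tau_k'\le\infty$ be the first time at which one of the rescaled profiles reaches its $\sigma_j$. The decomposition, including the weak convergence, is valid on $[0,\tau_k']$. Thus the $L^p$ norm of $u_k$ there is bounded, and it is at least $B-o(1)$ if $\tau_k'<\infty$. In case (1), a large $B$ forces $\tau_k'>\tau_k$. In case (2), $\tau_k'<\tau_k$; take the profile that determines $\tau_k'$ and use Proposition \ref{known}(1).
\end{proof}

\section{Exponential decay in a half-space}\label{S3}
For $\om\in\R$, define
\[
\Phi_\om(y)=\int_0^y\big(\om-\tfrac1{16}r^2\big)_+^{1/2}dr,\qquad\Phi=\Phi_{\ka^2}.
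\]
The function $\Phi_\om$ is odd, is concave on $[0,\infty)$, and equals $\pi\om_+$ for $y\ge4\sqrt{\om_+}$. For $\om\ge\ka^2$,
\begin{equation}\label{Phi}
\Phi_\om'\ge\tfrac{\sqrt\om}\ka\Phi',\qquad\Phi_\om\le\tfrac\om{\ka^2}\Phi\ \text{ on }[0,\infty),\qquad\Phi(y)\ge\tfrac\pi4\ka y\ \text{ on }[0,4\ka].
\end{equation}
For a line $\ell$ and $j\in\Z$, let $\Om_j^\ell=\{j\le\Phi(y-\ell(s))<j+1\}$, and write $\Om_j=\Om_j^0$. These layers are empty unless $-\pi\ka^2-1<j\le\pi\ka^2$. Put $\tilde u=u\one_{|y|\le e^L}$.

\begin{prop}\label{core}
Assume $\norm F_{L^{p'}}\le s_0^2$. Let $J$ be a short interval whose $L$-neighborhood $J^*$ is quiet, and let $\ell$ be a line with $|\ell|\le e^{2L}$ on $J^*$. Suppose that, for all short $J'\subset J^*$ and all $j\in\Z$,
\begin{align}
\norm u_{J'\cap\{e^L\le|y|\le e^{L^2}\}}&\le\La\eta,\label{gap}\\
\norm{\tilde u}_{J'\cap\Om_j^\ell}&\le A\min\{e^{-j},e^{-j/p}\}.\label{barrier}
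\end{align}
Then, with $C_*=C_*(d,\ep)$,
\[
\norm{\tilde u}_{J\cap\Om_j^\ell}\le(C_*A^{p-1}+L^{-1})e^{-(1+\ep)j},\qquad j\ge0.
\]
\end{prop}

\subsection{The Green function}
As in the Carleman estimates of \cite{KPV}, we choose the direction of time according to the sign of $\xi$. By \eqref{Duh},
\begin{equation}\label{rep}
u=P_-e^{it\De}f_-+P_+e^{it\De}f_++\mc K_0F,\qquad\mc K_0=P_-\mc D^++P_+\mc D^-.
\end{equation}
We say that an operator has \emph{reduced kernel} $k$ if it maps $G$ to
\[
\iint|tt'|^{-1/4}k(s-s';y,y')\,e^{i(t-t')\De_\perp}G(t',x_1')\,dt'dx_1'.
\]
If $|k|\le\ka\,\alpha(y)\beta(y')$ for $s,s'$ in short intervals $J,J'$, then its norm from $L^{p'}(J')$ to $L^p(J)$ is
\begin{equation}\label{Young}
\les\ka^{2/p}\norm\alpha_{L^p(\R)}\norm\beta_{L^p(\R)}.
\end{equation}
Indeed, let $\gamma=\frac3p-\frac12$. The dispersive estimate in $x_\perp$ and the Jacobians leave the kernel $|k|\,|2\sinh\frac{s-s'}2|^{-\gamma}$ with respect to $ds'dy'$. The $L^{p/2}$ norm of $|\sigma|^{-\gamma}$ on $J-J'$ is $O(\ka^{2/p-1})$, so Young's inequality gives \eqref{Young}.

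For $\pm(t-t')>0$, the reduced kernel $k_0$ of $\mc K_0$ is given by
\[
|tt'|^{-1/4}k_0=\pm\frac i{2\pi}\int_{\pm\xi<0}e^{i(x_1-x_1')\xi-i(t-t')\xi^2}d\xi,
\]
which is entire in $y'$. If $x_1>x_1'$, a rotation of the contour gives, for both signs,
\begin{equation}\label{k0mu}
|tt'|^{-1/4}k_0=\frac1{2\pi}\int_0^\infty e^{-\mu(x_1-x_1')+i(t-t')\mu^2}d\mu.
\end{equation}
For $\Im\om<\frac14$, define $\psi_\om$ and $\mc G$ by
\begin{gather}
|t|^{-\frac14}e^{i\om s}\psi_\om(y)=\int_0^{e^{-i\pi/4}\infty}e^{-\mu x_1+it\mu^2}\mu^{-\frac12+2i\om}d\mu,\label{psi}\\
\mc G(\om;y,y')=\frac1{2\pi^2}\psi_\om(y)\overline{\psi_{\bar\om}(-y')}.\notag
\end{gather}
Since \eqref{psi} solves the free equation on the line, $\phi=e^{iy^2/8}\psi_\om$ solves Weber's equation
\begin{equation}\label{Weber}
\phi''+\big(\tfrac1{16}y^2-\om\big)\phi=0.
\end{equation}
Let $\nu=\frac14(\frac12-\frac1p)$ and $b(y)=\jp y^{-\frac12+2\nu}$, so that $b\in L^p(\R)$.

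\begin{lem}\label{ODE}
\leavevmode
\begin{enumerate}
\item If $|\Im\om|\le\nu$ and $\varpi=\Re\om$, then $|\psi_\om(y)|\les\jp\om^Ce^{-\pi\varpi_-}b(y)e^{-\Phi_\varpi(y)}$.
\item For complex $|y|,|y'|\le1$, $\mc G$ continues analytically to the sector $\Sigma=\{|\om|\ge1,\,|\arg\om|\le\frac\pi3\}$, where $|\mc G|\les|\om|^{-1/2}e^{C|\om|^{1/2}(|y|+|y'|)}$.
\item For real $\om,y,y'$, any $0<\delta<1$ and any $n\ge0$,
\[
|\partial_\om^n\mc G|\les_{n,\delta}\jp\om^{-\frac12-n}e^{-\om_-}b(y)b(y')\,e^{\Phi_\om(y')-\Phi_\om(y)+\delta|\Phi_\om(y)|+\delta|\Phi_\om(y')|}.
\]
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $Y=C\jp\om$. On each half-line of $|y|\ge Y$, Volterra iteration gives a basis of solutions
\[
e^{\pm iy^2/8}|y|^{-\frac12\mp2i\om}\big(1+O(\jp\om^2y^{-2})\big),
\]
with the corresponding asymptotics for their derivatives. By Watson's lemma, on $y\ge Y$ the function $\phi$ is $\Gamma(\frac12+2i\om)=O(\jp\om^Ce^{-\pi|\varpi|})$ times the first of them. This proves (1) for $y\ge Y$.

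On $[-Y,Y]$, put $q=\frac1{16}y^2-\varpi$, $a=(1+|q|)^{1/2}$ and $\mc E=a|\phi|^2+|\phi'|^2/a$. Then
\[
|\mc E'|\le\Big(2\sqrt{q_-}+\frac{|a'|+2}a\Big)\mc E,\qquad\int_{-Y}^Y\frac{|a'|+2}a\,dy\les\log Y.
\]
Since $\int_y^\infty\sqrt{q_-}=\pi\varpi_+-\Phi_\varpi(y)$, Gronwall's inequality started at $Y$ proves the bound on $[-Y,Y]$, for $\phi'$ as well. For $y\le-Y$, expand $\phi$ in the basis above.

(2) From \eqref{psi},
\[
\phi(0)=\tfrac12e^{-\frac{i\pi}8+\frac{\pi\om}2}\Gamma(\tfrac14+i\om),\qquad\phi'(0)=-\tfrac12e^{-\frac{3i\pi}8+\frac{\pi\om}2}\Gamma(\tfrac34+i\om).
\]
Stirling's formula gives $\mc G(\om;0,0)=O(|\om|^{-1/2})$ and $\phi'(0)/\phi(0)=O(|\om|^{1/2})$ in $\Sigma$. Now apply Gronwall's inequality to \eqref{Weber}.

(3) Suppose that $\om\le C$ or $\max(|y|,|y'|)\ge1$. Apply (1) and Cauchy's estimate on discs of radius $\nu$. The powers of $\jp\om$ are absorbed by the spare decay in $\om_-$ or by the terms with $\delta$.

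In the remaining case, $\om$ is large and $\Phi_\om(y)=\sqrt\om y+O(1)$ on $[-2,2]$. On that interval, Volterra iteration gives solutions $e_\pm=e^{\pm\sqrt\om y}(1+O(|\om|^{-1/2}))$ of \eqref{Weber}, with $e_\pm(0)=1$, analytic for large $\om\in\Sigma$. Write $\phi=\phi(0)e_-+B(e_+-e_-)$. Using (1) at $y=0$ and $y=2$, we get $|B|\les|\om|^Ce^{-4\sqrt\varpi}$ for $|\Im\om|\le\nu$. In this strip, therefore,
\[
\mc G=\mc G(\om;0,0)\,e^{\frac i8(y'^2-y^2)}e_-(y)e_-(-y')+O(|\om|^Ce^{-2\sqrt\varpi}).
\]
Apply Cauchy's estimate with radius $c\delta\om$ to the first term, and with radius $\nu$ to the second.
\end{proof}

By \eqref{k0mu} and the Plancherel formula for the Mellin transform,
\begin{equation}\label{Mellin}
k_0(\sigma;y,y')=\int_\R e^{i\om\sigma}\mc G(\om;y,y')\,d\om,\qquad\sigma\ne0,
\end{equation}
when $y'<0<y$. By \eqref{Weber}, the bound (1) persists locally for complex $y'$, with an extra factor $e^{C|\Im y'|\jp\om^{1/2}}$. So both sides are real analytic in $y'<y$, and \eqref{Mellin} holds on that whole range.

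Let $\om_1=(1+2\ep)^2\ka^2$ and $\om_2=(1+3\ep)^2\ka^2\le(1+7\ep)\ka^2$. Let $\chi$ be a fixed smooth function of $\om/\ka^2$, equal to $1$ for $\om\le\om_1$ and to $0$ for $\om\ge\om_2$. Let $\mc K_\lo$ have reduced kernel $k_\lo=\int e^{i\om\sigma}\chi\,\mc G\,d\om$, for all $y,y'$, and put
\[
\mc K=\mc K_0-\mc K_\lo,\qquad k=k_0-k_\lo,\qquad N=\lceil10/\ep\rceil.
\]
Integration by parts, Lemma \ref{ODE}(3) and \eqref{Phi} give, for $y\ge0$,
\begin{equation}\label{klo}
|k_\lo|\les\ka\jp\sigma^{-N}b(y)b(y')\,e^{(\Phi(y')-\Phi(y))_++8\ep|\Phi(y')|}.
\end{equation}

\begin{lem}\label{kernel}
Let $J,J'$ be short, $\mathsf d=\jp{\ka^2\dist(J,J')}$ and $j\ge0$. Then
\[
\norm{\one_{J\cap\Om_j}\mc K\one_{J'\cap\Om_{j'}}}_{L^{p'}\to L^p}\les\mathsf d^{-N}
\begin{cases}e^{-(1+\ep)(j-j')},&j'+2\le2j/p,\\ e^{(j'-j)_++10\ep|j'|},&\text{otherwise.}\end{cases}
\]
\end{lem}
\begin{proof}
If $|j|\le\ka^2$, the layer $\Om_j$ has width $O(1/\ka)$ in $y$. Hence, for every $j$, the $L^p_y$ norm of $\ka^{1/p}b$ on $\Om_j$ is $O(\jp j)$. We use this in \eqref{Young}.

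In the first case, $\Phi(y')\le\frac2p\Phi(y)-1$, so $y'<y$ and $k=\int e^{i\om\sigma}(1-\chi)\mc G\,d\om$. For $\om\ge\om_1$, \eqref{Phi} gives
\[
\Phi_\om(y)-\Phi_\om(y')\ge\tfrac{\sqrt\om}\ka\big(\Phi(y)-\Phi(y')\big)\ge\tfrac{\sqrt\om}\ka(j-j'-1).
\]
The left side is also $\gtrsim|\Phi_\om(y)|+|\Phi_\om(y')|$. This is clear for $y'\le0$; for $y'>0$, use $\Phi_\om(y')\le\sqrt\om y'\les\frac{\sqrt\om}\ka\Phi(y')$. Lemma \ref{ODE}(3) with $\delta\ll\ep$ and integration by parts now yield
\[
|k|\les\ka\jp{\ka^2\sigma}^{-N}b(y)b(y')e^{-(1+\frac32\ep)(j-j')}.
\]
Since $\jp j\jp{j'}\les(j-j')^2$, the claim follows.

In the second case, put $m=1+|j'|$, so that $j\les m$. Estimating $\mc K_0$ by Lemma \ref{off} and $\mc K_\lo$ by \eqref{klo}, we bound the norm by
\[
Cm^2\jp{\dist(J,J')}^{-N}e^{(j'-j)_++8\ep m}.
\]
This suffices if $m\ge\sqrt\ka$ or $\mathsf d\le2e^{\ep m/N}$. Otherwise, $|y|+|y'|\les m/\ka\ll1$ and $\ka^2|\sigma|\sim\mathsf d$. For $y'<y$, rotate the part $\om\ge2\ka^2$ of the contour in \eqref{Mellin} about $2\ka^2$ by the angle $\frac\pi4\operatorname{sgn}\sigma$. This is justified by Lemma \ref{ODE} and the Phragm\'en--Lindel\"of principle applied to $\om^2e^{i\om\sigma}\mc G$. The new integral is analytic in $|y'|<1$, so it represents $k_0$ also for $y'\ge y$. Thus $k$ is the integral of $e^{i\om\sigma}(1-\chi)\mc G$ over the bent contour. Integrating by parts $N'$ times and using Lemma \ref{ODE}(2) with Cauchy's estimate, we get
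\[
|k|\les_{N'}\ka\,\mathsf d^{-N'}e^{Cm+Cm^2/\mathsf d}.
\]
As $\mathsf d\ge e^{\ep m/N}$, this is $O(\ka\mathsf d^{-N})$ for large $N'$, and \eqref{Young} finishes the proof.
\end{proof}

\subsection{Improvement of decay}
\begin{proof}[Proof of Proposition \ref{core}]
Apply the symmetry that turns $y-\ell$ into $y$, carrying $\tilde u$ along. Call a term negligible if its norm on the part of $J\cap\Om_j$ where $\tilde u=u$ by definition is $O(L^{-2}e^{-(1+\ep)j})$. The free waves in \eqref{rep} have norm $O(\eta)$ on $J$, so they are negligible by \eqref{param}.

The term $\mc K_\lo F$ depends only on the radiation. Indeed, rotating the contour in \eqref{psi} to $\mu=-i\xi$ gives
\[
|t'|^{-\frac14}e^{-i\om s'}\overline{\psi_\om(-y')}=e^{\frac{i\pi}4+\pi\om}\int_0^\infty e^{i\xi x_1'+it'\xi^2}\xi^{-\frac12-2i\om}d\xi.
\]
Hence, by \eqref{Duh},
\begin{gather*}
\mc K_\lo F=c|t|^{-\frac14}\int_0^\infty\vartheta_y(s-2\log\xi)\,e^{it\De_\perp}(\widehat f_+-\widehat f_-)(-\xi)\frac{d\xi}{\sqrt\xi},\\
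\vartheta_y(r)=\int e^{i\om r+\pi\om}\chi(\om)\psi_\om(y)d\om.
\end{gather*}
The function $\pi\om_+-\Phi_\om(y)$ increases with $\om$. So Lemma \ref{ODE}(1), Cauchy's estimate and \eqref{Phi} give $|\vartheta_y(r)|\les\ka^C\jp r^{-N}b(y)e^{\pi\om_2-(1+3\ep)j}$ on $\Om_j$. Split the $\xi$ integral at the points $e^{n/2}$ and use the Strichartz estimate in $x_\perp$. This yields
\[
\norm{\mc K_\lo F}_{J\cap\Om_j}\les\ka^Ce^{\pi\om_2-(1+3\ep)j}\sum_n\jp{\dist(n,J)}^{-N}\eta_n\les\ka^Ce^{\pi\om_2}\eta\,e^{-(1+3\ep)j},
\]
which is negligible by \eqref{param}.

It remains to estimate $\mc KF$. We split $F$ into four parts.

The part outside $J^*$ contributes $O(s_0^4L^{1-N})$ by Lemma \ref{kernel}, which is negligible. The part in the region \eqref{gap} contributes $O(\ka^2\La\eta\,e^{(1+10\ep)\pi\ka^2-j})$, which is negligible by \eqref{param}.

The part in $J^*$ beyond that region lies in $|y'|\ge\frac12e^{L^2}$, while $\tilde u$ lives in $|y|\le2e^{2L}$. Its image under $\mc K_\lo$ is $O(e^{-cL^2})$, by \eqref{klo} and the decay of $b$. By Lemma \ref{off}, its image under $\mc D^\pm$ is $O(e^{-cL^2})$ on $J\cap\{|y|\le e^{L^2/2}\}$ and $O(s_0^2)$ on $J$. The kernel of $P_\pm$ is $O(|x_1-x_1'|^{-1})$ off the diagonal, so this part is negligible too.

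The last part is $|\tilde u|^{4/d}\tilde u$ on $J^*$. By \eqref{barrier} and Lemma \ref{kernel}, it contributes at most $CA^{p-1}$ times
\[
\sum_{j'}e^{-(1+\ep)(j-j')}\min\{e^{-j'},e^{-j'/p}\}^{p-1}+\sum_{j'>2j/p-2}e^{(j'-j)_++10\ep|j'|-(p-1)j'}.
\]
Both sums are $O(e^{-(1+\ep)j})$, because $\frac{p-1}p<1<\frac{2(p-1)}p$ and $\ep$ is small.
\end{proof}

We apply Proposition \ref{core} to a moving family of lines. Given $n$, let
\begin{gather*}
\ell_Y(s)=Y\cosh\tfrac{s-n}2,\qquad e^{-L^2}\le Y\le e^L,\qquad\mc J=[n-4L^2,n+4L^2],\\
\mc N(Y)=\max\big\{e^j\norm{\tilde u}_{J\cap\Om_j^{\ell_Y}}:j\ge0,\ J\subset\mc J\text{ short}\big\}.
\end{gather*}
The function $\mc N$ is continuous, and $\mc N(e^L)=0$.

\begin{cor}\label{slide}
Assume that $\norm F_{L^{p'}}\le s_0^2$, that $\mc J$ is quiet, and that \eqref{gap} holds on $\mc J$. Suppose that $0<\mc N(Y)\le A$ and that \eqref{barrier} holds on $\mc J$ for $\ell_Y$ and all $j<0$. Then a maximizing pair $(J,j)$ satisfies $J^*\subset\mc J$, $\ell_Y\le e^{2L}$ on $J^*$, and
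\[
\mc N(Y)\le(C_*A^{p-1}+L^{-1})e^{-\ep j}.
\]
\end{cor}
\begin{proof}
Since $\mc N(Y)>0$, we have $\ell_Y\le e^L$ at some point of $J$. That point is within $3L^2$ of $n$, and $|\ell_Y'|\le\frac12\ell_Y$. So Proposition \ref{core} applies.
\end{proof}

\section{Extraction of a profile with one-sided decay}\label{S4}
In this section, constants may depend on $u$.

\begin{prop}\label{limit}
Assume that
\begin{equation}\label{tame}
\limsup_{t\to0}\norm u_{L^p([t,t+\la(t)^2]\times\R^d)}<\infty.
\end{equation}
After a possible reflection in $x_1$, there are $t_k\to0$, $x_k$, $\xi_k$ and $\la_k$, with $\la(t_k)/\la_k\to\sqrt{1-20\ep}$, such that
\[
e^{i\xi_k\cdot x}\la_k^{d/2}u(t_k,x_k+\la_kx)\weak U(0).
\]
Here $U$ is a global solution, $U\notin L^p(\R^{1+d})$, and
\begin{equation}\label{Udecay}
\norm U_{L^p([t,t+1]\times\{x_1\ge z\})}\les e^{-z},\qquad t\in\R,\ z\ge0.
\end{equation}
\end{prop}

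By \eqref{tame}, there is $A\ge4$, independent of $s_0$, such that $\norm u_J\le A$ for all short $J\subset[0,s_0]$. Thus $\norm u_{I_n}^p\les\La$ and $\norm F_{L^{p'}}\le s_0^2$. Fix a quiet interval as in \eqref{quiet}, and let $\mc W$ be its middle half. Fix a small constant $\delta_0>0$.

\subsection{Isolation of a core}
\begin{lem}\label{three}
Let $n\in\mc W$.
\begin{enumerate}
\item If $\sqrt\eta\le\delta\le\delta_0$ and $J\subset\mc W$ is an interval with $\norm u_J\ge\delta$, then $|J|\ge(\delta/\La)^{C\delta^{-p}}$.
\item There is a set $\mc L_n$ of at most $\La^{C_0}$ lines such that the norm of $u$ on $I_n\setminus\bigcup_{\ell\in\mc L_n}\{|y-\ell|\le1\}$ is at most $\delta_0/2$.
\item Let $0\le r<r'$, and let $\ell$ be a line. Suppose that
\[
\norm u_{I_m\cap\{re^{-\La^4}\le|y-\ell|\le r'e^{\La^4}\}}\le\delta_0
\]
for all $m\in(n,n+\La^4]$, or for all $m\in[n-\La^4,n)$. Then $\norm u_{I_n\cap\{r\le|y-\ell|\le r'\}}\les\eta$.
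\end{enumerate}
\end{lem}
\begin{proof}
(1) We may assume $\norm u_J=\delta$. Let $J'$ be the interval of length $(\La/\delta)^{2p}|J|$ immediately preceding $J$, and suppose $|J'|\le1$. If $\norm u_{J'}\le\delta$, then \eqref{Duh} and Lemma \ref{off} give $\delta\les\eta+\delta^{p-1}+\La(\delta/\La)^2$, which is false. So $J$ is immediately preceded by an interval of norm $\delta$ and length at most $|J'|$. If the claim failed, we could repeat this more than $(A/\delta)^p$ times inside one short interval, contradicting the choice of $A$.

(2) We use Bourgain's decomposition \cite{B,BV}. Divide $I_n$ into $O(\La\mu^{-p})$ intervals on which $u$ has norm at most $\mu$. On each of them, $u$ is a free wave of mass $M(u)$ up to $O(\mu^{p-1})$. The total error is $o(1)$ if $\mu$ is a large negative power of $\La$.

Given $\delta=\La^{-C}$, apply Proposition \ref{known}(5) repeatedly to each free wave, subtracting an orthogonal projection each time. Each step removes mass at least $\delta^C$. So, up to an error $\delta$ in $L^p$, the wave is a sum of at most $\delta^{-C}$ bounded multiples of packets $\g e^{it\De}\varphi$.

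The function $e^{it\De}\varphi$ is bounded in $L^\infty_tL^p_x$ and has norm $O(R^{-c})$ outside the spacetime ball of radius $R$. Hence a packet of scale larger than $Re^{-n/2}$ has norm $O(R^{-c})$ on $I_n$. Any other packet has norm $O(R^{-c})$ on $I_n$ outside a set $|y-\ell|\les R^2$, which is covered by $O(R^2)$ unit slabs around lines. Take $R$ to be a large power of $\La$.

(3) We treat the first alternative, with $\ell=0$. For $\sigma\in I_n$, let $a_k(\sigma)$ be the largest norm of $u$ on the sets
\[
I_m\cap\{s\ge\sigma\}\cap\{re^{-\La^4+2k\La^2}\le|y|\le r'e^{\La^4-2k\La^2}\},\qquad n\le m\le n+\La^4-k\La^2.
\]
Use $u=e^{it\De}f_++\mc D^-F$ to estimate $a_{k+1}(\sigma)$. By the two cases of Lemma \ref{off}, the sources more than $\La^2$ later in time, and those outside the $k$-th annulus, contribute $O(e^{-c\La^2})$. Therefore
\[
a_{k+1}(\sigma)\le C\eta+Ca_k(\sigma)^{p-1}.
\]
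We have $a_0(n+1)\le\delta_0$. If $a_k(\sigma)\le\delta_0$, then $a_{k+1}(\sigma)\le\delta_0/2$. We can then lower $\sigma$ across an interval on which $u$ has norm $\delta_0/2$, and keep the bound $\delta_0$. After $O(\La)$ steps we reach $\sigma=n$. After $O(\La)$ further steps, $a_k(n)\les\eta$.
\end{proof}

\begin{lem}\label{isolate}
After a translation and a boost, there is $n\in\mc W$ such that \eqref{gap} holds on $\mc J=[n-4L^2,n+4L^2]\subset\mc W$, and $\norm{\tilde u}_{I_n}\ge\La^{-C}$.
\end{lem}
\begin{proof}
Call $\ell\in\mc L_n$ \emph{heavy at $n$} if $\norm u_{I_n\cap\{|y-\ell|\le1\}}\ge\delta_1\coloneqq\frac12\delta_0\La^{-C_0}$.

Suppose that $u$ has norm greater than $\delta_0$ on $I_n\cap\{r\le|y-\ell|\le r'\}$, where $r'\ge1$. By Lemma \ref{three}(2), it has norm at least $\delta_1$ on the intersection of this set with the slab around some heavy line $\ell'$. By Lemma \ref{three}(1), that intersection has diameter at least $e^{-\La^C}$ in $s$. Hence
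\begin{equation}\label{near}
r-1\les|\ell-\ell'|_n\le r'e^{\La^C}.
\end{equation}

Let $\ell$ be heavy at $n$. Since $\delta_1\gg\eta$, Lemma \ref{three}(3) and \eqref{near} give a line $\ell'$, heavy at some $m\in(n,n+\La^4]$, with $|\ell-\ell'|_m\le e^{\La^C}$. Iterate until the index is within $\La^4$ of the right end of $\mc W$. The changes of the coefficient $a_+$ are bounded by a geometric series with sum $O(e^{\La^C}e^{-n/2})$. Arguing backward in time controls $a_-$ in the same way. Let $\mc Z$ be the set of lines whose $a_+$ comes from a heavy line at the right end and whose $a_-$ comes from one at the left end. Then $\#\mc Z\le\La^C$, and
\begin{equation}\label{shadow}
\min_{\ell'\in\mc Z}|\ell-\ell'|_n\le e^{\La^C}\qquad\text{whenever $\ell$ is heavy at $n\in\mc W$.}
\end{equation}

For $\ell,\ell'\in\mc Z$, the set $\{s:1\le|\ell-\ell'|_s\le e^{2L^2}\}$ consists of at most two intervals of length $O(L^2)$. Since $|\mc W|=L^3$, some interval $\mc W'\subset\mc W$ of length $12L^2$ avoids all these sets.

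Among any $\La^2$ consecutive indices in $\mc W$, there is one with $\norm u_{I_n}>\delta_0$. Otherwise, by \eqref{Duh} and Lemma \ref{off}, the free evolution of $u$ from the end of this stretch up to time $0$ would have norm $O(\delta_0^{p-1})+o(1)$, and $u$ would not blow up. So there is a heavy line at some $n$ near the middle of $\mc W'$. Move the corresponding element of $\mc Z$ to $0$ by a symmetry. Then $\norm{\tilde u}_{I_n}\ge\delta_1$.

By \eqref{shadow}, a line heavy at $m\in\mc W'$ satisfies either $|\ell|_m\le2e^{\La^C}$ or $|\ell|_m\ge\frac12e^{2L^2}$. By \eqref{near}, $u$ then has norm at most $\delta_0$ on $I_m\cap\{e^{L/2}\le|y|\le e^{3L^2/2}\}$. Lemma \ref{three}(3) gives \eqref{gap}.
\end{proof}

\subsection{Nonexistence of totally reflected waves}
\begin{lem}\label{reflect}
Let $U\in L^p(\R^{1+d})$ be a solution, with scattering states $U_\pm$ at $t=\pm\infty$. If $P_+U_+=P_-U_-=0$, then $U=0$.
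\end{lem}
\begin{proof}
Let $U^h=U(\cdot+he_1)$, $D^h=U^h-U$ and $a_h=\norm{D^h_-}_{L^2}$. Strichartz estimates on finitely many intervals give $\norm{D^h}_{L^p\cap L^\infty L^2}\les a_h$. The states $D^h_\pm$ are orthogonal, so
\begin{equation}\label{Dh}
a_h\le\norm{D^h_+-D^h_-}_{L^2}\les\big\|(|U|^{4/d}+|U^h|^{4/d})D^h\big\|_{L^{p'}}.
\end{equation}
Suppose that $\partial_1U_-\notin L^2$. Then $a_h/|h|\to\infty$ as $h\to0$. So $D^h/a_h\to0$ in distributions, and hence in $L^2_{\rm loc}$ by compactness. Approximating $|U|^{4/d}$ in $L^{(d+2)/2}$ by test functions, we find that the right side of \eqref{Dh} is $o(a_h)$. This is a contradiction.

Thus $\partial_1U_-\in L^2$ and $\partial_1U\in L^p\cap L^\infty L^2$. The momentum in $x_1$ is then conserved, and $\int\xi\norm{\widehat U_+}^2d\xi=\int\xi\norm{\widehat U_-}^2d\xi$. The two sides have opposite signs, so $U_\pm=0$.
\end{proof}

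\subsection{The contact point}
\begin{proof}[Proof of Proposition \ref{limit}]
\emph{Step 1.} Take $n$ from Lemma \ref{isolate}. We claim that, after a possible reflection, there are a short $J$ with $J^*\subset\mc J$, a line $\ell$ with $|\ell|\le e^{2L}$ on $J^*$, and an index $0\le j_0\le C$, such that
\begin{equation}\label{contact}
\norm{\tilde u}_{J\cap\Om^\ell_{j_0}}\gtrsim1,\qquad\norm{\tilde u}_{J'\cap\Om_j^\ell}\les e^{-j}\quad(j\ge0,\ J'\subset J^*\text{ short}).
\end{equation}
If $\mc N(Y)=1$ for some $Y$, either for $u$ or for its reflection, this follows from Corollary \ref{slide}.

Otherwise, $\mc N(e^{-L^2})<1$ for both. Let $b_k$ be the maximum of $e^j\norm{\tilde u}_{J\cap\Om_j}$ over $u$ and its reflection, $j\ge0$, and short $J\subset\{|s-n|\le L^2-kL\}$. On this range $\ell_{e^{-L^2}}\le1/\ka$, so $b_0\le A$. Proposition \ref{core} with $\ell=0$ gives $b_{k+1}\le C_*b_k^{p-1}+L^{-1}$. If $C_*b_1^{p-2}\le\frac12$, then $b_k\les L^{-1}$ for $k\sim\La$, which contradicts $\norm{\tilde u}_{I_n}\ge\La^{-C}$. Thus $b_1\gtrsim1$. By Proposition \ref{core}, the pair attaining $b_1$ has $j\le C$. This proves \eqref{contact} with $\ell=0$.

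\emph{Step 2.} Let $s_0$ run through a sequence, indexed by $k$, tending to infinity. Move $\ell$ to $0$. Let $t_k$ be the initial time of $J$, and put
\[
\la_k=|t_k|^{1/2}/\ka,\qquad u_k(t,x)=\la_k^{d/2}u(t_k+\la_k^2t,\la_kx).
\]
Then $\la(t_k)/\la_k\to\sqrt{1-20\ep}$. On each fixed unit time interval, $u_k$ has norm at most $2A$ for large $k$. By \eqref{contact} and \eqref{gap}, for each fixed $t$ and all $z\ge0$,
\begin{equation}\label{ukdecay}
\norm{u_k}_{L^p([t,t+1]\times\{z\le x_1\le s_0\})}\les\exp\big(-\Phi((1-o(1))z/\ka)\big).
\end{equation}
Moreover, $u_k$ has norm $\gtrsim1$ on $S=[0,1]\times\{0\le x_1\le C\}$.

By Lemma \ref{profile}(1), there are symmetries $\g_k$ such that $w_k=\g_k^{-1}u_k\weak U\ne0$ and $\g_kU$ has norm $\gtrsim1$ on $S$. So the preimage of $S$ meets a fixed compact set in measure $\gtrsim1$. After a bounded translation, the origin is mapped into $S$. The variables $(\tau,z)$ of $w_k$ are then related to those of $u_k$ by
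\[
t=O(1)+\mu_k^2\tau,\qquad x_1=O(1)+\mu_k(z_1+v_k\tau),
\]
and the measure condition forces $\mu_k\les1$ and $\mu_k|v_k|\les1$. If $v_k$ is bounded, we absorb its limit into $U$ and assume $v_k=0$. Otherwise, we may assume $v_k\to\pm\infty$.

\emph{Step 3.} We exclude $\mu_k\to0$. In that case $w_k$ is bounded in $L^p(|\tau|\le\mu_k^{-2})$, so $U\in L^p(\R^{1+d})$. Lemma \ref{three}(1) gives $\mu_k\ge\La^{-C}$.

Let $\mc F\varphi\in C_c^\infty$. If $v_k=0$, choose either sign and assume that $\mc F\varphi$ is supported in $\pm\xi_1>0$. Otherwise, choose the sign of $v_k$. Let $\pm\tau\in[\mu_k^{-3/2},\mu_k^{-3/2}+1]$. Duhamel's formula and $e^{i\tau\De}\varphi\in L^p$ show that
\[
\jp{w_k(\tau),e^{i\tau\De}\varphi}\to\jp{U_\pm,\varphi},
\]
uniformly in such $\tau$. On the other hand, $e^{i\tau\De}\varphi$ is $o(1)$ in $L^2$ outside a set of measure $O(\mu_k^{-C})$ on which $c\mu_k^{-1/2}\le x_1\le\La^C$. By \eqref{ukdecay} and H\"older's inequality, the integral of the pairing over $\tau$ is
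\[
o(1)+O\big(\mu_k^{-C}e^{-c\min(\mu_k^{-1/2},\,\La)}\big)=o(1).
\]
Hence $\jp{U_\pm,\varphi}=0$. This gives $U=0$, directly if $|v_k|\to\infty$ and by Lemma \ref{reflect} if $v_k=0$. That is a contradiction.

\emph{Step 4.} So $\mu_k\sim1$. After absorbing the convergent parameters into $U$, the $\g_k$ consist of phases, and of translations and boosts in $x_\perp$. The limit $U$ is global, and \eqref{ukdecay} gives \eqref{Udecay}. If $U\in L^p(\R^{1+d})$, we test \eqref{Udecay} against $e^{i\tau\De}\varphi$ as in Step 3 and let $\tau\to\pm\infty$. This gives $P_\pm U_\pm=0$, contradicting Lemma \ref{reflect}.
\end{proof}

\section{A monotonicity formula for the tail mass}\label{S5}
The contact argument gives information near a single time. The following estimate controls a time average. Its constants depend only on $d$. Let $B_r=[-r,r]^d$.

\begin{prop}\label{mono}
Let $u$ be an $H^1$ solution on a $t$-interval $I$ with $\frac12\le|I|\le1$. Let $K,D\ge1$ and $H\ge C_d(K+\log D)$. Suppose that
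\begin{gather*}
M(u)+\int_I\big(\norm{\na u}_{L^2}^2+\norm u_{L^p}^p\big)dt\le K,\\
\inf_{t\in I}\norm{u(t)}_{L^2(B_D)}^2\ge\tfrac14M(Q),\qquad\norm u_{L^p(I\times(B_{2D}\setminus B_D))}\le e^{-H}.
\end{gather*}
Then $H^2/D^2\les K+D^2$.
\end{prop}

We use one-dimensional marginals, as in the bilinear virial identities of \cite{PV}, but the weight depends on the logarithm of the tail mass. A time-averaged logarithmic density appears in \cite[Section 3.2]{KK}.

\begin{proof}
By approximation we may assume $u\in C^0H^2$, which justifies the calculations.

\emph{Step 1: truncation.} Persistence of regularity and local smoothing give
\[
\norm u_{L^\infty H^1}+\norm u_{L^2H^{3/2}(B_{2D})}\le D^Ce^{CK}.
\]
Let $\zeta$ be a standard cutoff, equal to $1$ on $B_{4D/3}$ and supported in $B_{5D/3}$, and put $w=\zeta u$. By interpolation, $(i\partial_t+\De+|u|^{4/d})w$ has $L^2_{t,x}$ norm at most $e^{-H/4}$.

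Write $x$ for $x_1$. Let $H'=H/20$, and let $\delta=\delta(d)\le M(Q)/20$ be small. Define
\begin{gather*}
\rho=\norm w_{L^2_\perp}^2,\qquad P=\int\zeta^2|u|^pdx_\perp,\\
m=\delta e^{-H'}+\int_x^\infty\rho,\qquad\Pi=2\Im\int_x^\infty\!\!\int\bar ww_x\,dx_\perp.
\end{gather*}
The local conservation laws read
\[
m_t=-\Pi_x+r_1,\qquad\Pi_t=4\norm{w_x}_{L^2_\perp}^2-\rho_{xx}-\tfrac4{d+2}P+r_2,
\]
where $\norm{r_1}_{L^1L^\infty}+\norm{r_2}_{L^1(I\times[-2D,2D])}\le e^{-H/5}$. Since $m\ge\delta e^{-H/20}$, these errors contribute $O(1)$ below, and we omit them from the formulas.

\emph{Step 2: the identity.} Put
\[
l=\log\frac\delta m,\qquad G=g+ih=\frac{\rho+i\Pi}m,\qquad q=\frac1m\norm{2w_x+\bar Gw}_{L^2_\perp}^2.
\]
As $x$ crosses $[-2D,2D]$, $l$ increases from below $-1$ to $H'$. Direct calculation gives
\begin{gather*}
l_x=g,\qquad l_t=h_x-gh,\qquad\bar G_x=\frac1m\int\bar w(2w_x+\bar Gw)dx_\perp,\\
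q=\tfrac4m\norm{w_x}_{L^2_\perp}^2-g|G|^2+(|G|^2)_x,\qquad\rho_{xx}=m(g_{xx}-3gg_x+g^3).
\end{gather*}
It follows that
\begin{equation}\label{Burgers}
h_t+\big(\tfrac12(h^2-g^2)+g_x\big)_x=q-\tfrac4{d+2}\tfrac Pm,\qquad|G_x|^2\le gq.
\end{equation}
Also, $\rho+i\Pi=-2\int_x^\infty\!\int w\bar w_x$, so $|G|^2\le4\norm{w_x}_{L^2}^2/m$. With $\mc B(t)=\delta^{-1}(1+\norm{w_x}_{L^2}^2)$, we get
\begin{equation}\label{top}
\sup_{|l|\le1}|G|^2+\int_{|l|\le1}(q+g+g|G|^2)dx\les\mc B.
\end{equation}

Let $\chi$ be a smooth increasing function, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Let $W(x,l)=\chi(l)e^{\alpha x-l/H'}$, where $\alpha=a/D$ and $a$ is a small absolute constant. By \eqref{Burgers},
\begin{multline*}
\frac d{dt}\int Wh\,dx=\int W\Big(q-\tfrac4{d+2}\tfrac Pm+\tfrac\alpha2(h^2-g^2)+\alpha g_x\Big)dx\\
+\int W_l\Big(\Re(\bar GG_x)-\tfrac12g|G|^2\Big)dx.
\end{multline*}
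All integrands vanish for $|x|\ge2D$. On $l\ge1$ we have $W\sim1$, $W_l=-W/H'$, and
\[
|\alpha g_x|+|GG_x|/H'\le\tfrac12q+\alpha^2g+g|G|^2/H'^2.
\]
Since $\int_{l\ge1}g\,dx=H'-1$, H\"older's inequality gives $\frac1{H'}\int_{l\ge1}g^3\gtrsim H'^2/D^2$. For small $a$, this integral also absorbs $\int_{l\ge1}(\alpha g^2+\alpha^2g)$. On $0\le l\le1$ we use \eqref{top}. With $q_*(t)=\int_{l\ge1}q\,dx$, we obtain
\[
\frac d{dt}\int Wh\ge\frac\alpha2\int Wh^2+c\Big(q_*+\frac{H^2}{D^2}\Big)-C\mc B-C\int_{l\ge0}\frac Pm.
\]
Multiply by $\mu(t)=\dist(t,\partial I)^2$ and integrate. Since $|\mu'\int Wh|\le\frac\alpha2\mu\int Wh^2+CD^2$,
\begin{equation}\label{almost}
\frac{H^2}{D^2}+\int\mu q_*\,dt\les D^2+\frac K\delta+\int\mu\int_{l\ge0}\frac Pm\,dx\,dt.
\end{equation}

\emph{Step 3: the nonlinear term.} For integers $0\le k\le H'$, let $m_k=\delta e^{-k}$ and $w_k=\chi(l-k+1)w$. Then $\norm{w_k}_{L^2}^2\les m_k$. Up to an error of size $O(\sqrt{m_k})$ in $L^1L^2$,
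\[
(i\partial_t+\De+|u|^{4/d})w_k=\chi'\big(G_xw+g(2w_x+\bar Gw)-g^2w\big)+\chi''g^2w.
\]
By \eqref{Burgers} and \eqref{top}, $g^2\les(k+1)(q_*+\mc B)$ on $-1\le l\le k$. So the right side has $L^2$ norm $O(\sqrt{m_k}(k+1)(q_*+\mc B))$.

Divide any interval $I'\subset I$ into pieces on which the integral of $(k+1)(q_*+\mc B)+\norm u_{L^p}^p$ is small; a similar partition is used in \cite[Lemma 2.2]{Z}. On each piece, the Strichartz estimate gives $\norm{w_k}_{L^p_{t,x}}\les\sqrt{m_k}$. Therefore
\[
\int_{I'}\norm{w_k}_{L^p}^pdt\les m_k^{p/2}(k+1)\Big(\frac K\delta+\int_{I'}q_*\,dt\Big).
\]
Integrate this over the superlevel sets $I'$ of $\mu$, divide by $m_k$, and sum over $k$. The difference between $P$ and $\int|w|^pdx_\perp$ comes from $B_{2D}\setminus B_D$ and contributes $O(1)$. So the last term in \eqref{almost} is
\[
\les1+\delta^{2/d}\Big(\frac K\delta+\int\mu q_*\,dt\Big).
\]
A small choice of $\delta$ completes the proof.
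\end{proof}

\section{Proofs of Theorem \ref{thm1}, Theorem \ref{thm2}, and Corollary \ref{cor}}
\begin{proof}[Proof of Theorem \ref{thm1}]
We may assume that $\mc C(r)<M(Q)$ for all $r$. Then \eqref{tame} holds. Otherwise, we could find times $t_k\to0$ and subintervals of $[t_k,t_k+\la(t_k)^2]$, of length $o(\la(t_k)^2)$, on which the $L^p$ norm diverges. Lemma \ref{profile}(2) would then give $\mc C(1)\ge M(Q)$.

Let $U$ be given by Proposition \ref{limit}. By weak convergence,
\begin{equation}\label{Fatou}
\sup_{x_0}\int_{|x-x_0|\le r\sqrt{1-20\ep}}|U(0)|^2dx\le\mc C(r),\qquad r>0.
\end{equation}
Since $U\notin L^p(\R^{1+d})$, Proposition \ref{known}(1) gives $M(U)\ge M(Q)$. This proves (1), and shows that $M(U)=M(Q)$.

We claim that, under the hypothesis of (2), $U$ is $e^{it}Q$ up to a symmetry. For $d\le15$, this is Proposition \ref{known}(2). Let $u_0\in H^1$. By \eqref{H1conc}, $\la(t)\norm{\na u(t)}_{L^2}$ is bounded. So $v_k=\la_k^{d/2}u(t_k,x_k+\la_k\cdot)$ is bounded in $H^1$, and $E(v_k)\to0$. Since $U\ne0$, the $\xi_k$ are bounded. Along a subsequence, $v_k\weak V$, where $V$ is a modulation of $U(0)$. The Brezis--Lieb lemma gives $E(v_k-V)\to-E(V)$.

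If $E(V)>0$, Proposition \ref{known}(4) yields a weak limit of translates of $v_k-V$ with mass greater than $M(Q)$. The translations diverge, so this is also a weak limit of translates of $v_k$. That contradicts $\mc C\le M(Q)$. Hence $E(V)\le0$, and Proposition \ref{known}(3) proves the claim.

Thus $|U(t,x)|=\mu^{-d/2}Q((x-x_0-vt)/\mu)$. Since $Q(x)=e^{-(1+o(1))|x|}$, the decay \eqref{Udecay} forces $\mu\le1$. Inserting this in \eqref{Fatou} and letting $\ep\to0$ gives \eqref{sharp} for every $r>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
We choose small constants $\theta,\ep,A,\gamma$, in this order, depending only on $d$. Let $k(s)=|t|(\norm{\na u}_{L^2}^2+\norm u_{L^p}^p)$. By energy conservation, it suffices to exclude
\[
\int_0^{s_0}k(s)\,ds\le\gamma s_0\La
\]
for large $s_0$. Assume this inequality; then $\norm F_{L^{p'}}\le s_0^2$. By \eqref{scaling} and \eqref{H1conc}, after a translation, $u(t_0)$ has mass at least $\frac12M(Q)$ in $|x|\le\La|t_0|^{1/2}$.

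\emph{Step 1: choice of a time.} There is an integer $n\in[s_0/4,s_0/2]$ with these properties:
\begin{itemize}
\item $[n-L^3,n+L^3]$ is quiet in each coordinate direction;
\item for each $i$, $u(t_0)$ has $L^2$ norm at most $\eta$ on $\{e^{-L^3}\le e^{n/2}|x_i|\le e^{L^3}\}$;
\item $\int_{[n-r,n+r]\cap[0,s_0]}k\les\gamma\La r$ for all $r\ge1$.
\end{itemize}
Indeed, the first two fail for $o(s_0)$ indices, by \eqref{quiet} and mass conservation. The third holds for at least half of the indices, by the maximal inequality.

\emph{Step 2: exterior smallness.} Put $\varrho(s)=\sqrt{\gamma\La\jp{s-n}}$. By the Cauchy--Schwarz inequality,
\[
\int_t^{t_0}\norm{\na u}_{L^2}dt'\les|t|^{1/2}\varrho(s).
\]
For a Lipschitz function $\zeta(x)$ we have $|\frac d{dt}\norm{\zeta u}_{L^2}|\le2\norm{\na\zeta}_{L^\infty}\norm{\na u}_{L^2}$. Comparing with the time $t_0$, we get
\begin{equation}\label{inner}
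\norm{u(t)}^2_{L^2(|x|\le C\varrho|t|^{1/2})}\ge\tfrac14M(Q),\qquad s\in I_n.
\end{equation}
In the same way, for $|s-n|\le5L^2$ and $1\le r\le e^L$,
\[
\norm{u(t)}_{L^2(r/4\le|y|\le4e^{L^2})}\les\vartheta\coloneqq\eta+\varrho/r.
\]

Fix a short $J\subset\mc J$, and scale so that $|t|\approx1$ on $J$. Take $r=e^L$ or $r=\min\{e^L,\frac12\inf_J\ell_{\theta\ka}\}$. In both cases $\vartheta\jp{s-n}\les\sqrt\gamma/\theta$. Choose cutoffs $\zeta_i(x_1)$, $0\le i\le\ka$, supported in $\{r/4\le|y|\le4e^{L^2}\}$ and equal to $1$ on $\{r\le|y|\le e^{L^2}\}$. We can arrange that $\zeta_i=1$ on $\operatorname{supp}\zeta_{i+1}$ and $|\zeta_i'|^2+|\zeta_i''|\les\ka^2/r^2$.

The commutator $[\De,\zeta_i]u$ has $L^1L^2$ norm $O(\varrho/r)$ on $J$. Let $a_i$ be the integral of $|u|^p$ over $J\cap\operatorname{supp}\zeta_i$. Split $J$ into $O(1+a_i)$ pieces on which this integral is small, and apply the Strichartz estimate to $\zeta_iu$ on each piece. This gives $a_{i+1}\les\vartheta^p(1+a_i)$. Since $a_0\les\varrho^2$, iteration yields $a_{\lfloor\ka\rfloor}\les\vartheta^p$. The two choices of $r$ give \eqref{gap} on $\mc J$, and
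\begin{equation}\label{ext}
\norm{\tilde u}_{J\cap\{y\ge\frac12\ell_{\theta\ka}\}}\les\sqrt\gamma/\theta.
\end{equation}

\emph{Step 3: sliding.} Fix $A$ with $C_*A^{p-2}\le\frac12$, and take $\gamma$ so small that the norm in \eqref{ext} is at most $A$. Let $\theta\ka\le Y\le e^L$. For $-\frac14\theta\ka^2\le j<0$, the layer $\Om_j^{\ell_Y}$ lies in the region \eqref{ext}. For $j<-\frac14\theta\ka^2$, we have $\norm u_J\le L\le Ae^{|j|/p}$, because $\ep\ll\theta$. Thus \eqref{barrier} holds for all $j<0$.

By Corollary \ref{slide}, $\mc N(Y)=A$ would imply $A\le\frac12A+L^{-1}$, which is false. By continuity, $\mc N(\theta\ka)<A$. The same holds in each of the directions $\pm e_i$.

Rescale $I_n$ to $I=[-1,-1/e]$, and put $D=4\theta\ka$. On $I\times\{D\le x_1\le2D\}$ we have $\Phi(y-\ell_{\theta\ka})\ge\frac\pi2\theta\ka^2$. Summing over layers, short intervals and directions gives
\[
\norm u_{L^p(I\times(B_{2D}\setminus B_D))}\le e^{-\theta\ka^2}.
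\]
In view of \eqref{inner}, Proposition \ref{mono} applies with $H=\theta\ka^2$ and $K=C\gamma\La$. It gives $\ka^2\le C_d(\gamma+\theta^2)\ka^2$, which is false for small $\theta$ and $\gamma$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The integral of $\la^{-2}$ up to time $t$ is $(\frac1{2\pi}+o(1))s\log s$, so the first claim follows from Theorem \ref{thm2}. For the second, we may assume that $\la(t)\norm{\na u(t)}_{L^2}$ is bounded. Energy conservation then gives \eqref{tame}. The proof of Theorem \ref{thm1} shows that $v_k$ converges weakly in $H^1$ to a ground state of width $\mu\le1$. Hence $\liminf_k\la_k\norm{\na u(t_k)}_{L^2}\ge\norm{\na Q}_{L^2}$. Let $\ep\to0$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BV} P. B\'egout and A. Vargas. Mass concentration phenomena for the $L^2$-critical nonlinear Schr\"odinger equation. \emph{Trans. Amer. Math. Soc.} 359 (2007).
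\bibitem{BN} H. Berestycki and L. Nirenberg. On the method of moving planes and the sliding method. \emph{Bol. Soc. Brasil. Mat.} 22 (1991).
\bibitem{B} J. Bourgain. Refinements of Strichartz' inequality and applications to 2D-NLS with critical nonlinearity. \emph{Int. Math. Res. Not.} (1998).
\bibitem{Caz} T. Cazenave. \emph{Semilinear Schr\"odinger Equations}. Courant Lecture Notes 10, 2003.
\bibitem{D15} B. Dodson. Global well-posedness and scattering for the mass critical nonlinear Schr\"odinger equation with mass below the mass of the ground state. \emph{Adv. Math.} 285 (2015).
\bibitem{D1} B. Dodson. A determination of the blowup solutions to the focusing, quintic NLS with mass equal to the mass of the soliton. arXiv:2104.11690.
\bibitem{D2} B. Dodson. A determination of the blowup solutions to the focusing NLS with mass equal to the mass of the soliton. arXiv:2106.02723.
\bibitem{Fr} G. M. Fraiman. Asymptotic stability of manifold of self-similar solutions in self-focusing. \emph{Sov. Phys. JETP} 61 (1985).
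\bibitem{HK} T. Hmidi and S. Keraani. Blowup theory for the critical nonlinear Schr\"odinger equations revisited. \emph{Int. Math. Res. Not.} (2005).
\bibitem{KPV} C. E. Kenig, G. Ponce, and L. Vega. On unique continuation for nonlinear Schr\"odinger equations. \emph{Comm. Pure Appl. Math.} 56 (2003).
\bibitem{KRS} C. E. Kenig, A. Ruiz, and C. D. Sogge. Uniform Sobolev inequalities and unique continuation for second order constant coefficient differential operators. \emph{Duke Math. J.} 55 (1987).
\bibitem{KV} R. Killip and M. Visan. Nonlinear Schr\"odinger equations at critical regularity. In \emph{Evolution Equations}, Clay Math. Proc. 17, 2013.
\bibitem{KK} B. Kwak and S. Kwon. A universal bound on the blow-up rate for the focusing mass-critical nonlinear Schr\"odinger equation. arXiv:2602.21968.
\bibitem{LPSS} M. J. Landman, G. C. Papanicolaou, C. Sulem, and P.-L. Sulem. Rate of blowup for solutions of the nonlinear Schr\"odinger equation at critical dimension. \emph{Phys. Rev. A} 38 (1988).
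\bibitem{MR05} F. Merle and P. Rapha\"el. Profiles and quantization of the blow up mass for critical nonlinear Schr\"odinger equation. \emph{Comm. Math. Phys.} 253 (2005).
\bibitem{MR06} F. Merle and P. Rapha\"el. On a sharp lower bound on the blow-up rate for the $L^2$ critical nonlinear Schr\"odinger equation. \emph{J. Amer. Math. Soc.} 19 (2006).
\bibitem{P} G. Perelman. On the formation of singularities in solutions of the critical nonlinear Schr\"odinger equation. \emph{Ann. Henri Poincar\'e} 2 (2001).
\bibitem{PV} F. Planchon and L. Vega. Bilinear virial identities and applications. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 42 (2009).
\bibitem{W} M. I. Weinstein. Nonlinear Schr\"odinger equations and sharp interpolation estimates. \emph{Comm. Math. Phys.} 87 (1983).
\bibitem{Z} L. Zhang. Mass decomposition at finite-time blow-up for the focusing mass-critical nonlinear Schr\"odinger equation. arXiv:2612.14629.
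\end{thebibliography}
\end{document}
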